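\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\OO}{\mathcal O}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\title{An Oka--Grauert Principle for Temperate Curvature.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every topological vector bundle of rank at least $n$ on a smooth affine variety of dimension $n$ has a holomorphic structure with a Hermitian metric whose curvature grows polynomially. In rank greater than $n$ this structure is unique up to an isomorphism of finite order. Hence the finite order $K$-theory of Griffiths and Cornalba--Griffiths equals topological $K$-theory, and every rational cohomology class of even degree is represented by an analytic cycle with polynomial volume growth. The same holds on relatively compact subanalytic Stein domains in Stein manifolds. On an arbitrary Stein domain of $\C^n$ we obtain a nonlinear form of Skoda's temperate Dolbeault lemma.
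\end{abstract}

\textbf{Keywords}: Oka principle, temperate cohomology, finite order, analytic cycles, $L^2$ estimates, Toeplitz operators, families of Fredholm operators.

\section{Introduction}

Let $X$ be a connected complex manifold of dimension $n\ge1$ of one of the following kinds.

(A) A smooth closed algebraic subvariety of $\C^N$, with the Euclidean metric. We set $\tau=2+|z|$.

(B) A relatively compact subanalytic Stein open subset of a Hermitian Stein manifold. We set $\tau=2+d(z,\partial X)^{-1}$.

A quantity is \emph{temperate} if it is bounded by $\tau^C$ for some $C$, and \emph{of finite order} if it is bounded by $\exp(\tau^C)$. A \emph{bundle of finite order} is a holomorphic vector bundle with a smooth Hermitian metric of temperate curvature. An \emph{isomorphism of finite order} is a holomorphic isomorphism $\Phi$ such that $\|\Phi\|$ and $\|\Phi^{-1}\|$ are of finite order.

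\begin{theorem}\label{main}
a) Every topological complex vector bundle of rank $r\ge n$ on $X$ is isomorphic to a bundle of finite order.

b) If two bundles of finite order of rank $r>n$ are topologically isomorphic, there is an isomorphism of finite order between them.

In particular the Grothendieck group of bundles of finite order is the topological group $K^0(X)$.
\end{theorem}

\begin{corollary}\label{cycles}
Let $p\ge1$. Every class in $H^{2p}(X,\mathbb Q)$ has a positive multiple which is the class of a closed analytic set $Z$ of pure codimension $p$ with
$$\mathrm{vol}\,(Z\cap\{\tau<R\})=O(R^C)\quad\text{for some }C.$$
\end{corollary}

For the next statement no assumption on the boundary is needed.

\begin{theorem}\label{nonlin}
Let $\Omega\subset\C^n$ be a Stein domain and $\tau=\max(2,|z|,d(z,\partial\Omega)^{-1})$. Let $\alpha$ be an $r\times r$ matrix of smooth $(0,1)$-forms, temperate together with its first derivatives, with $\db\alpha+\alpha\wedge\alpha=0$. If $r>n$, there is a smooth map $g:\Omega\to GL_r(\C)$ such that
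\begin{equation}
\db g+\alpha g=0,\qquad \|g\|+\|g^{-1}\|\le\exp(\tau^C).
\end{equation}
\end{theorem}

H.~Skoda [Sk2020] proved that the Dolbeault cohomology of temperate currents vanishes on every relatively compact Stein open subset of a Stein manifold; P.~Schapira [Scha2020] treated the subanalytic case independently. For $\C^n$ such results go back to [Le1964] and [Sk1971]. Sharp estimates in negative Sobolev spaces are now known on strictly pseudoconvex domains [SY2021], [Yao2024]. All these results are linear. By exponentiation they lead to line bundles of finite order, and they show that the growth in theorem \ref{nonlin} is the natural one.

H.~Grauert [Gra1958] proved that on a Stein manifold the holomorphic and topological classifications of vector bundles agree. On an affine variety Hodge theory forbids algebraic representatives in general. P.~Griffiths [Gri1972] and M.~Cornalba and P.~Griffiths [CG1975] asked how transcendental the representatives must be, and proposed finite order as the answer. They settled the case of line bundles and divisors. To our knowledge the question has remained open in higher rank, even stably, and for cycles of higher codimension. Theorem \ref{main} answers it in $K$-theory and in all ranks $r>n$, with finite order defined by the curvature. Corollary \ref{cycles} answers it for cycles. We do not settle existence for $1<r<n$ or uniqueness for $1<r\le n$, and we do not look for the best exponents.

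The proof does not use Grauert's theorem. It has four steps. First, the Koszul complex of $w-z$ on weighted Bergman spaces resolves a bundle of finite order by Hilbert spaces. The temperate Dolbeault lemma, with operator coefficients, gives it a holomorphic temperate parametrix modulo a Schatten class. This is a linear problem. Second, Toeplitz operators turn a topological bundle into a holomorphic temperate family of Fredholm operators, and a topological isomorphism into a congruence between two such families. Third, a random constant perturbation makes the family surjective with a polynomial lower bound, so that its kernel has temperate curvature. Finally we show that congruent surjective families have stably isomorphic kernels, with bounds of finite order.

Several ingredients are classical when growth is ignored. These are the index of families [At1967], Toeplitz index theory [BdM1979], Koszul complexes of Bergman spaces [EP1996], holomorphic families of kernels and their splittings [Sh1970], [CD1978], and cancellation by transvections [Ba1964]. That operator ideals make algebraic $K$-theory topological is known from the work on Karoubi's conjecture, see [CT2008]. We estimate small singular values through the distance from one row to the others, as in [RV2008].

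Section \ref{prelim} contains the preliminary results and section \ref{fred} the results on Fredholm families. We prove the stable theorem for domains of $\C^N$ in section \ref{stable}, and deduce the statements above in section \ref{ext}.

\section{Preliminary definitions and results}\label{prelim}

From now on $\Omega$ is a Stein domain of $\C^N$, and
$$\tau=\max(2,|z|,d(z,\partial\Omega)^{-1}),\qquad \Omega_R=\{\tau<R\},\qquad \omega=i\partial\db|z|^2.$$
The function $\log\tau$ is a plurisubharmonic (psh) exhaustion. On the ball $B(z,\tau(z)^{-2}/4)$, $\tau$ differs from $\tau(z)$ by at most $1/2$. So temperate holomorphic maps have temperate derivatives. The letter $C$ denotes constants which may change from line to line. For an operator $A$ we put $\gamma(A)=\inf_{|v|=1}|A^*v|$, which is positive if and only if $A$ is onto.

If $s$ is a holomorphic section of a bundle whose curvature is bounded by $\Lambda$, then $|s(w)|^2e^{C\Lambda|w-z|^2}$ is psh. For a bundle of finite order and every large $C'$ we therefore have
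\begin{equation}\label{mean}
|s(z)|^2\le\tau(z)^C\int_{B(z,\tau(z)^{-C'})}|s|^2,
\end{equation}
with $C$ independent of the rank. We recall three $L^2$ theorems. For a) and c) see [Sk1978] and [Dem2012], Chapter VIII. For b) see [OT1987] and [Dem2000].

\begin{theorem}\label{L2}
Let $D\subset\C^N$ be pseudoconvex, $E$ a Nakano semipositive bundle on $D$, and $\psi$ a psh function. The following problems have solutions whenever the right hand sides are finite.

a) If $i\Theta_E\ge c\,\omega\otimes\mathrm{Id}$ for a continuous function $c>0$, and $f$ is a closed $E$-valued $(0,q)$-form, $q\ge1$: $\db u=f$ with $\int|u|^2e^{-\psi}\le\int c^{-1}|f|^2e^{-\psi}$.

b) If $e\in E_z$: $s(z)=e$ with $s$ holomorphic and $\int|s|^2(1+|w-z|^2)^{-N-1}\le C_N|e|^2$.

c) If $\mu:E\to\C^M$ is a holomorphic surjection and $f\in\C^M$: $\mu s=f$ with $s$ holomorphic and
$$\int|s|^2(\det\mu\mu^*)^{-N-1}e^{-\psi}\le(N+1)\int\langle(\mu\mu^*)^{-1}f,f\rangle(\det\mu\mu^*)^{-N-1}e^{-\psi}.$$
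\end{theorem}

For $L\ge1$ the function $\tau^L(1+|z|^2)^2$ has Levi form at least $2\tau^L\omega$. By Richberg's theorem there is a smooth function $\phi=\phi_L$ which differs from it by at most $1$ and satisfies $i\partial\db\phi\ge\tau^L\omega$. It is temperate, and it has bounded oscillation on balls $B(z,\tau(z)^{-C})$. If $E$ is of finite order and $L$ is large, then $E$ with its metric multiplied by $e^{-\phi}$ satisfies the hypothesis of a) with $c=\tau^{L-1}$.

\begin{lemma}\label{div}
Let $E$ be a bundle on $\Omega$ with curvature bounded by $\tau^{C_0}$. The constants $C$ below depend only on $C_0$ and $N$.

a) Let $\sigma\ge0$ be a convex nondecreasing function and $\rho\le\infty$. Let $\mu:E\to\C^M$ be holomorphic on $\Omega_\rho$, with $\|\mu\|,\gamma(\mu)^{-1}\le e^{\sigma(\tau)}$. Then $\mu$ has a holomorphic right inverse $s$ with $\log\|s\|\le CM(\sigma(\tau+1)+\tau^C)$ on $\Omega_{\rho-1}$.

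b) Let $R\ge16$, $a\ge0$, and let $f$ be a holomorphic section on $\Omega_{R^2}$ with $|f|\le1$. There is a holomorphic section $\tilde f$ on $\Omega$ with
$$|\tilde f-f|\le e^{R^C}R^{-a/2}\ \text{ on }\Omega_R,\qquad|\tilde f|\le R^Ce^{\tau^C}\tau^a\ \text{ on }\Omega.$$
For scalar functions, $e^{R^C}$ and $e^{\tau^C}$ may be replaced by $R^C$ and $\tau^C$.
\end{lemma}

\begin{proof}
Multiply the metric by $e^{-\phi}$. For a), apply theorem \ref{L2}c to the basis vectors of $\C^M$ with $\psi=CM(\sigma(\tau)+\tau)$, and use (\ref{mean}).

For b), let $\chi$ be a cutoff function of $\tau$, equal to $1$ on $\Omega_{R^2/2}$ and supported in $\Omega_{R^2}$. Solve $\db u=f\db\chi$ by theorem \ref{L2}a with $\psi=2a\log^+(\tau/2R)$. The right hand side of the estimate is at most $R^C(R/4)^{-2a}$. Put $\tilde f=\chi f-u$ and use (\ref{mean}). For scalar functions use the metric $(1+|z|^2)^{-1}$ instead of $e^{-\phi}$.
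\end{proof}

A normed holomorphic bundle $E$ of finite rank is called \emph{projective} if its identity map factors through a trivial bundle $\OO^q$ by holomorphic maps of finite order. We write $E\sim E'$ if there is an isomorphism of finite order $E\oplus\OO^k\to E'\oplus\OO^{k'}$ for some $k,k'$. If $E\sim0$, then $E$ is projective.

\begin{lemma}\label{split}
Let $t:E\to\OO^q$ and $t':\OO^{q'}\to E$ be holomorphic. Suppose that $\|t\|$, $\|t'\|$, $\gamma(t^*)^{-1}$, $\gamma(t')^{-1}$ are of finite order. Then $t'Bt=1$ for a holomorphic matrix $B$ of finite order, so $E$ is projective.

A holomorphic map $\mu:V\to W$ of projective bundles, with $\|\mu\|$ and $\gamma(\mu)^{-1}$ of finite order, has a holomorphic right inverse of finite order.
\end{lemma}

\begin{proof}
The matrix $A=tt'$ has constant rank $r$, and its $r\times r$ minors $\Delta_\nu$ satisfy $\sum|\Delta_\nu|\ge\exp(-\tau^C)$. By lemma \ref{div}a, $\sum g_\nu\Delta_\nu=1$ with $g_\nu$ of finite order. Let $B_\nu$ be the adjugate of the $\nu$-th submatrix, completed by zeros. Then $AB_\nu A=\Delta_\nu A$. So $B=\sum g_\nu B_\nu$ satisfies $ABA=A$, that is $t'Bt=1$. For the last statement take $E=W$, and take for $t'$ the composite of $\mu$ with a split surjection $\OO^{q'}\to V$.
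\end{proof}

We also need the temperate Dolbeault lemma with vector coefficients. Let $\mathcal V$ be a dual Banach space. Let $\mathcal T^q(\mathcal V)$ be the space of $\mathcal V$-valued $(0,q)$-forms $f$ such that $f$ and $\db f$ are norm continuous and temperate.

\begin{lemma}\label{dolb}
The complex $(\mathcal T^\bullet(\mathcal V),\db)$ is exact in positive degrees.
\end{lemma}

\begin{proof}
Multiply the Bochner--Martinelli--Koppelman kernel by a cutoff function with temperate derivatives, equal to $1$ for $|z-\zeta|<\tau(z)^{-2}/16$ and to $0$ for $|z-\zeta|>\tau(z)^{-2}/4$. This gives a formula
$$v=\db Gv+G\db v+G'v,$$
where $G$ preserves continuous temperate forms and $G'$ has a smooth temperate kernel with the same support condition.

Let $f$ be closed and let $\xi$ belong to the predual of $\mathcal V$. For a fixed large $C$, theorem \ref{L2}a gives a solution $v_\xi$ of $\db v_\xi=\langle f,\xi\rangle$ of minimal norm in $L^2(\tau^{-C})$. It is a bounded linear function of $\xi$. Hence $\xi\mapsto G'v_\xi(z)$ defines a $\mathcal V$-valued form $w(z)$, which is temperate and locally Lipschitz. The form $u=Gf+w$ satisfies $\langle u,\xi\rangle=v_\xi-\db Gv_\xi$, so $\db u=f$.
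\end{proof}

\section{Temperate families of Fredholm operators}\label{fred}

Hilbert spaces are separable. A \emph{temperate family} is a holomorphic map from $\Omega$ to the bounded operators between two fixed Hilbert spaces, with temperate norm. Let $\J$ be the ideal of those families whose Schatten norm $\|\cdot\|_p$ is temperate for some $p<\infty$. We write $\equiv$ for equality modulo $\J$.

A family $A$ \emph{has temperate lifts} if every $y\in\im A(z)$ has a preimage of norm at most $\tau(z)^C|y|$. It is \emph{temperately onto} if $\gamma(A)\ge\tau^{-C}$. Given an orthonormal basis $(e_l)$, $\pi_m$ denotes the orthogonal projection on the span of $e_1,\dots,e_m$.

\begin{lemma}\label{basis}
Let $Q\in\J$, with $\|Q\|_p\le\tau^{C_0}$. The target of $Q$ has an orthonormal basis such that $\|(1-\pi_m)Q(z)\|\le1/R$ whenever $\tau(z)\le R$ and $m\ge R^C$. Here $C$ depends only on $p,C_0,N$. The same holds for $Q(z)(1-\pi_m)$ and a basis of the source.
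\end{lemma}

\begin{proof}
For $R=2^j$, choose at most $R^C$ points of $\{\tau\le R\}$ such that every value of $Q$ on this set is within $1/2R$ of its value at one of them. At each of these points at most $R^C$ singular values exceed $1/2R$. List the corresponding singular vectors by increasing $j$, add at each stage one term of a dense sequence, and orthonormalize.
\end{proof}

We say that such a basis is \emph{adapted} to $Q$. A \emph{random form} is a linear form $\xi=\sum_l\xi_l\,l^{-1}e_l^*$, where the $\xi_l$ are independent and uniformly distributed in the unit disc. We always have $\|\xi\|\le2$.

\begin{lemma}\label{prob}
a) Let $F$ be a subspace of dimension at least $d$ on which $|\pi_mx|\ge|x|/m$. For every linear form $y$ on $F$, $\mathbb P(\|y+\xi|_F\|\le\eps)\le(m^3\eps)^{2d}$.

b) Let $Y\subset\Omega$ be such that $Y\cap\Omega_R$ can be covered by $R^C\eps^{-2n}$ balls of radius $\eps$, for all $R\ge2$ and $\eps\le1$. Let $\Lambda(t)\ge t$ be nondecreasing, and let $f\ge0$ be a random function on $Y$. Suppose that for each $z\in Y$, with $\Lambda=\Lambda(\tau(z))$,
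$$|f(w)-f(z)|\le\Lambda|w-z|\ \text{ if }|w-z|\le\Lambda^{-1},\qquad \mathbb P(f(z)<\eps)\le(\Lambda\eps)^{2n+2}\ \text{ for all }\eps>0.$$
Then with positive probability $f\ge\Lambda(\tau+1)^{-C}$ on $Y$, where $C$ does not depend on $\Lambda$.
\end{lemma}

The hypothesis on $Y$ always holds with $n=N$.

\begin{proof}
a) Take orthonormal vectors $x_1,\dots,x_d$ in $F$. The $m\times d$ matrix $(l^{-1}e_l^*(x_i))$ has singular values at least $m^{-2}$. By the Cauchy--Binet formula one of its maximal minors has squared modulus at least $m^{-5d}$. Fix the variables $\xi_l$ not involved in this minor and integrate in the others.

b) Put $\Lambda_j=\Lambda(j+1)$ and $\eps_j=\Lambda_j^{-C'}$. Take a net of mesh $\eps_j/\Lambda_j$ in $Y\cap\{j\le\tau<j+1\}$. The probability that $f<2\eps_j$ at some point of the net is at most $\Lambda_j^C\eps_j^2$. For $C'$ large the sum over $j\ge2$ is less than $1$. If none of these events occurs, $f\ge\eps_j$ on the $j$-th set.
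\end{proof}

\begin{lemma}\label{kernel}
Let $A$ be a temperate family with temperate lifts, defined on $H$.

a) $\ker A$ and $\im A$ are holomorphic subbundles. The orthogonal projection on $\ker A$ and the Moore--Penrose inverse of $A$ are smooth, with temperate first derivatives.

b) Suppose that $A$ has a left inverse modulo $\J$. Then $E=\ker A$ has finite rank and is a bundle of finite order. In a suitable basis,
\begin{equation}\label{thin}
|\pi_mx|\ge|x|/2\qquad\text{for }x\in E_z,\ m\ge\tau(z)^C.
\end{equation}
There is a constant operator $t:H\to\C^q$ with $|tx|\ge\tau(z)^{-C}|x|$ for $x\in E_z$.
\end{lemma}

\begin{proof}
a) Let $B$ be the Moore--Penrose inverse of $A(z)$, and put $U(w)=1+B(A(w)-A(z))$. On a ball $B(z,\tau(z)^{-C})$, $U$ is close to $1$, and $BA(w)=BA(z)U(w)$. So $\ker A(w)\subset U(w)^{-1}\ker A(z)$. A unit vector $x$ of the larger space has $|A(w)x|\le\tau^C|w-z|$, so it lies at distance less than $1$ from the smaller one. Therefore
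\begin{equation}\label{triv}
\ker A(w)=U(w)^{-1}\ker A(z).
\end{equation}
This proves the statements on the kernel and on its projection $\Pi$. The Moore--Penrose inverse is $(A^*A+\Pi)^{-1}A^*$. For the image, use the transposed family.

b) There is $Q\in\J$ with $x=Q(z)x$ on $E_z$. So the rank $r$ is finite, and (\ref{thin}) holds in a basis adapted to $Q$. The curvature of $E$ is bounded by $C|d\Pi|^2$. Let $t$ consist of $q=r+N+1$ independent random forms, and let $f(z)$ be the minimum of $|tx|$ on the unit sphere of $E_z$. An $\eps$-net of this sphere and lemma \ref{prob}a with $d=1$ give $\mathbb P(f(z)<\eps)\le\tau^C\eps^{2q-2r}$ for $\eps\le1$. We conclude by lemma \ref{prob}b.
\end{proof}

In the next statement the main case is $a=0$.

\begin{proposition}\label{generic}
Let $a:H_1\to H'$, $h:H_2\to H'$, $b:H'\to H_2$ be temperate families. Suppose that $a$ has temperate lifts, $ba=0$, $bh\equiv1$, and that $(a,h):H_1\oplus H_2\to H'$ has a right inverse modulo $\J$. Suppose that the Fredholm operator $H_2\to H'/\im a(z)$ induced by $h(z)$ has index greater than $N$. Then $(a,h+K)$ is temperately onto for some constant Hilbert--Schmidt operator $K$.
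\end{proposition}

\begin{proof}
Write $(a,h)S=1-Q$ with $S=(S_1,S_2)$, and $bh=1-Q'$. Take a basis $(e'_i)$ of $H'$ adapted to $Q$, and a basis of $H_2$ adapted to $Q'$ on the source side. Let $K=\sum_ii^{-1}e_i'\otimes\xi^{(i)}$, with independent random forms $\xi^{(i)}$. Then $\|K\|_2\le2$, and both $\|(1-\pi_m)K\|$ and $\|K(1-\pi_m)\|$ are at most $2m^{-1/2}$. Put $T=(a,h+K)$ and fix $z$.

Suppose that $|T^*v|<\eps$ with $|v|=1$. We have
$$v=S^*T^*v+Q^*v-S_2^*K^*v.$$
If $\eps$ is less than a suitable power of $\tau^{-1}$ and $m$ is a suitable power of $\tau$, this gives $1\le\frac12+\tau^C|\pi_mv|$. So $|v_i|\ge\tau^{-C}$ for some $i\le m$.

Let $K^{(i)}$ be $K$ without its $i$-th row, and
$$F_i=\{x\in H_2:\ (h+K^{(i)})x\in\im a\}.$$
This space is independent of $\xi^{(i)}$, and $\dim F_i>N$ by the hypothesis on the index. On $F_i$ we have $x=Q'x-bK^{(i)}x$. As above, $|\pi_{m'}x|\ge|x|/m'$ on $F_i$, with $m'\le\tau^C$.

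For $x\in F_i$ choose $x_1$ with $ax_1+(h+K^{(i)})x=0$ and $|x_1|\le\tau^C|x|$. Then $T(x_1,x)=i^{-1}\xi^{(i)}(x)e_i'$. Pairing with $v$ gives $\|\xi^{(i)}|_{F_i}\|\le\tau^C\eps$. By lemma \ref{prob}a and summation over $i\le m$,
$$\mathbb P(\gamma(T(z))<\eps)\le(\tau^C\eps)^{2N+2}.$$
For the remaining values of $\eps$ this is trivial. Lemma \ref{prob}b ends the proof.
\end{proof}

The following result is the basis of uniqueness.

\begin{proposition}\label{invar}
Let $T_0\equiv T_1:H\to H'$ be temperate families, temperately onto and invertible modulo $\J$. Then $\ker T_0\sim\ker T_1$.
\end{proposition}

Following the kernel along a path by a differential equation would cost a second exponential. Instead we exchange the equations one at a time, in such a way that only $R^C$ exchanges have a noticeable effect on $\Omega_R$.

\begin{proof}
\emph{Step 1: the induction.} We may suppose $\dim H'=\infty$. Write $T_0S=1-Q$ and $ST_0=1-Q'$. Fix $C_0\ge1$ with $\|T_a\|,\|S\|,\gamma(T_a)^{-1}\le\tau^{C_0}$ for $a=0,1$. Put
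$$R_0=100,\qquad R_{k+1}=R_k^2,\qquad \eps_k=R_k^{-4C_0-1}.$$
By lemma \ref{basis} there are a basis of $H'$ and integers $N\le m_0<m_1<\cdots$, with $m_k\le R_k^C$, such that $\varpi_k=1-\pi_{m_k}$ satisfies
$$\|\varpi_k(T_1-T_0)\|\le\eps_{k+1},\qquad\|\varpi_kQ\|\le1/2\qquad\text{on }\Omega_{R_{k+1}}.$$
On this set $\varpi_kT_0:H\to\varpi_kH'$ has the holomorphic right inverse
\begin{equation}\label{rinv}
S(1-\varpi_kQ)^{-1}|_{\varpi_kH'},\qquad\text{of norm at most }2R_{k+1}^{C_0}.
\end{equation}
Let $F_k^a=\ker\varpi_kT_a$. By lemma \ref{kernel} these bundles have finite rank, and their curvature is bounded by $\tau^C$ uniformly in $k$.

Fix an integer $K$. For $0\le k\le K$ put $\rho_k=R_{K+1}-3(K-k)$. With a constant $C_1$ to be chosen, define $\sigma_K=1$ and
\begin{equation}\label{rec}
\sigma_k(t)=1+R_k^{C_1}\big[\sigma_{k+1}(t+3)-1+(t+1-R_k)_+^{C_1}\big].
\end{equation}
The function $\sigma_k$ is convex, nondecreasing, and equal to $1$ for $t\le R_k-1$. By descending induction we construct holomorphic isomorphisms $\Phi_k:F_k^0\oplus\OO\to F_k^1\oplus\OO$ on $\Omega_{\rho_k}$ with
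\begin{equation}\label{ind}
\|\Phi_k-1\|\le\eps_k\ \text{ on }\Omega_{R_k},\qquad\log\|\Phi_k^{\pm1}\|\le\sigma_k(\tau)\ \text{ on }\Omega_{\rho_k}.
\end{equation}
Here $1$ is the inclusion in $H\oplus\C$. For $\Phi_K$, take the projection $F_K^0\to F_K^1$ along the image of (\ref{rinv}), and the identity on $\OO$.

Suppose $\Phi_{k+1}$ is given. Write $R=R_k$ and $\sigma=\sigma_{k+1}$. The constants $C$ below do not depend on $k$, $K$ or $C_1$. Call a quantity \emph{controlled} if it is at most
$$\exp\big(R^C(\sigma(\tau+3)+\tau^C)\big)\quad\text{on }\Omega_{\rho_k}.$$
On $\Omega_R$ it is then at most $\exp R^C$. A product of $R^C$ uniformly controlled quantities is controlled. It suffices to find $\Phi_k$ satisfying the first inequality of (\ref{ind}), with $\Phi_k^{\pm1}$ controlled. Indeed $t\le R(t+1-R)$ for $t\ge R$, so the second inequality follows if $C_1$ is large.

\emph{Step 2: a chain of surjections.} Put $F=F_{k+1}^0\oplus\OO$ and $M=m_{k+1}-m_k+1\le R^C$. Define $\lambda^a:H\oplus\C\to\C^M$ by
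$$\lambda^a(x,t)=\big((\pi_{m_{k+1}}-\pi_{m_k})T_ax,\ t\big).$$
Consider the two surjections $\lambda=\lambda^0|_F$ and $\lambda'=\lambda^1\Phi_{k+1}$ from $F$ to $\C^M$. Then $\ker\lambda=F_k^0$, and $\Phi_{k+1}$ maps $\ker\lambda'$ onto $F_k^1$.

Every $x\in F_{k+1}^0$ satisfies $x=(S\pi_{m_{k+1}}T_0+Q')x$. Apply lemma \ref{basis} to this operator divided by $m_{k+1}$. We get a basis of $H\oplus\C$ such that $|\pi_mx|\ge|x|/2$ on $F$ for $m\ge(R\tau)^C$. With independent random forms for this basis, put
$$\lambda''=\lambda+\frac{\eps_{k+1}}{2M}\,(\xi^{(1)},\dots,\xi^{(M)}).$$
Pass from $\lambda$ to $\lambda''$, and then to $\lambda'$, by changing one row at a time. This gives maps $\mu_0=\lambda,\mu_1,\dots,\mu_{2M}=\lambda'$.

Each $\mu=\mu_j$ has a set $I$ of random rows, and its other rows all come from $\lambda$ or all come from $\lambda'$. Fix $z$, and let $\Lambda_0=\tau^Ce^{\sigma(\tau)}$ bound $\|\mu\|$, $\gamma(\lambda)^{-1}$ and $\gamma(\lambda')^{-1}$. If $|v|=1$ and $|\mu^*v|<\eps\le1/4\Lambda_0$, the part of $v$ indexed by $I$ has norm at least $1/4\Lambda_0^2$. So some random row has norm at most $4M\Lambda_0^2\eps$ on the common kernel of the other rows. That kernel is independent of this row and has dimension greater than $m_0\ge N$. By lemma \ref{prob}a,
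$$\mathbb P\big(\min_j\gamma(\mu_j(z))<\eps\big)\le(\Lambda\eps)^{2N+2},\qquad\Lambda=(R\tau)^Ce^{C\sigma(\tau+1)}.$$
The Lipschitz condition of lemma \ref{prob}b holds on $\Omega_{\rho_{k+1}-1}$, by Cauchy's inequalities in the trivializations (\ref{triv}). We can therefore fix $\lambda''$ such that on this set
$$\|\mu_j\|,\ \gamma(\mu_j)^{-1}\le\exp\big(C(\sigma(\tau+2)+R\tau)\big)\qquad(0\le j\le2M).$$
By lemma \ref{div}a, each $\mu_j$ has a controlled holomorphic right inverse $s_j^0$.

\emph{Step 3: the exchanges.} Let $s_j$ be any right inverses of the $\mu_j$. Let $i$ be the row in which $\mu_{j-1}$ and $\mu_j$ differ, and let $\mu_{j,i}$ be this row of $\mu_j$. Define
\begin{equation}\label{link}
L_j(x,t)=\big(y-\mu_{j,i}(y)\,s_je_i,\ \mu_{j,i}(y)\big),\qquad y=x+t\,s_{j-1}e_i.
\end{equation}
This is an isomorphism $\ker\mu_{j-1}\oplus\OO\to\ker\mu_j\oplus\OO$, since both sides are identified with the common kernel of the other rows. Its inverse has the same form.

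On $\Omega_{R^2}$ there is a preferred choice. By (\ref{rinv}), $\lambda$ has there a holomorphic right inverse $s$ with $\|s\|\le2R^{2C_0}$. Also $\|\mu_j-\lambda\|\le3R^{2C_0}\eps_{k+1}$ there, so $\|\mu_js-1\|\le6\eps_k/R$. Take $s_j=s(\mu_js)^{-1}$. Then the first component of $L_j(x,t)$ is the projection of $x$ on $\ker\mu_j$ along $\im s$. The second is $\mu_{j,i}(x)+c_jt$, with $|c_j-1|\le1/2$. Therefore
\begin{equation}\label{comp}
L_{2M}\cdots L_1(x,t)=\big(\Psi x,\ e^g(t+\beta(x))\big)\qquad\text{on }\Omega_{R^2}.
\end{equation}
Here $\Psi=1-s_{2M}\lambda'$ on $\ker\lambda$, so $\|\Psi-1\|\le12\eps_k/R$. The function $g$ and the linear form $\beta$ on $F_k^0$ are holomorphic, with $|g|\le2M$ and $\|\beta\|\le\exp R^C$.

\emph{Step 4: approximation.} Apply the scalar case of lemma \ref{div}b to $g/2M$, with $a$ a large constant. We get $\tilde g$ holomorphic on $\Omega$, with $|\tilde g|\le(R\tau)^C$, and $|\tilde g-g|\le\eps_{k+1}$ on $\Omega_R$. So $e^{\pm\tilde g}$ are controlled.

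Now fix a large $C'$, and apply lemma \ref{div}b with $a$ a large power of $R$. We get controlled holomorphic $\tilde\beta$ and $s_j^1$ which approximate $\beta$ and $s_j$ on $\Omega_R$. The maps
$$\tilde s_j=s_j^1+s_j^0(1-\mu_js_j^1)$$
are controlled right inverses of the $\mu_j$. Since $\|s_j^0\|\le\exp R^C$ on $\Omega_R$, we can arrange that $\|\tilde s_j-s_j\|$ and $\|\tilde\beta-\beta\|$ are at most $\exp(-R^{C'})$ on $\Omega_R$. Let $\tilde L_j$ be given by (\ref{link}) with the $\tilde s_j$, and put
$$\Phi_k=(\Phi_{k+1}|_{\ker\lambda'}\oplus1)\,\tilde L_{2M}\cdots\tilde L_1\,\Xi,\qquad\Xi(x,t)=(x,\ e^{-\tilde g}t-\tilde\beta(x)).$$
Then $\Phi_k^{\pm1}$ are controlled. On $\Omega_R$, replacing $\tilde s_j,\tilde\beta$ by $s_j,\beta$ changes $\Phi_k$ by at most $\exp(R^C-R^{C'})\le\eps_{k+1}$. By (\ref{comp}) the result of this replacement is $\Phi_{k+1}\Psi\oplus e^{g-\tilde g}$, which is within $\eps_k/2$ of the inclusion. The induction is complete.

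\emph{Conclusion.} By (\ref{rec}),
$$\sigma_0(t)=1+\sum_{j<K}(R_0\cdots R_j)^{C_1}(t+3j+1-R_j)_+^{C_1}.$$
In each nonzero term $R_j\le2t$, and $R_0\cdots R_j\le R_j^2$. So $\sigma_0(t)\le t^{C_2}$ for $t\ge2$, with $C_2$ independent of $K$. Let $K\to\infty$. Montel's theorem, applied to $\Phi_0$ and $\Phi_0^{-1}$, gives an isomorphism of finite order $F_0^0\oplus\OO\to F_0^1\oplus\OO$ on $\Omega$. Finally $F_0^a\sim\ker T_a$, by lemma \ref{div}a applied to $T_a:F_0^a\to\C^{m_0}$.
\end{proof}

\section{Proof of the stable theorem in a domain of $\C^N$}\label{stable}

\begin{theorem}\label{stablethm}
Let $\Omega$ be any Stein domain of $\C^N$.

a) Let $P$ be a $C^1$ map from $\Omega$ to the orthogonal projections of $\C^m$, with temperate derivative. Then the bundle $\im P$ is topologically isomorphic, up to trivial summands, to the kernel of a temperate family which is temperately onto and invertible modulo $\J$.

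b) Let $E_0,E_1$ be bundles of finite order, and let $u:E_0\to E_1$ be a unitary $C^1$ isomorphism with $\db u$ temperate. Then $E_0\sim E_1$.
\end{theorem}

For a bundle $V$ of finite order, let $\mathcal H(V)$ be the space of holomorphic sections with $\int|f|^2e^{-\phi}<\infty$. Here $\phi=\phi_L$, and $L$ is always large with respect to the data. The variable of integration is denoted by $w$. For a bounded measurable bundle map $a:V\to V'$, the Toeplitz operator $T_a$ sends $f\in\mathcal H(V)$ to the orthogonal projection of $af$ on $\mathcal H(V')$. The Hankel operator is $\mathsf H_af=af-T_af$. The operator $T_{ba}-T_bT_a$ is $b\mathsf H_a$ followed by an orthogonal projection.

\begin{lemma}\label{hankel}
If $a$ is bounded and locally Lipschitz with $|\db a|^2\le\tau^{L-3}$, then $\|\mathsf H_a\|\le1/2$ and $\mathsf H_a$ belongs to a Schatten class. If moreover $a$ is unitary, $T_a$ is invertible.

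If $a$ is bounded, and outside a compact set is locally Lipschitz with $|\db a|^2=O(\tau^{L-3})$, then $\mathsf H_a$ is compact.
\end{lemma}

\begin{proof}
$\mathsf H_af$ is the minimal solution of $\db v=(\db a)f$. By theorem \ref{L2}a, $\mathsf H_a^*\mathsf H_a\le T_{\tau^{-2}}\le1/4$. By (\ref{mean}) the Bergman density of $\mathcal H(V)$ is temperate. So by Jensen's inequality, for large $p$,
$$\operatorname{tr}(T_{\tau^{-2}})^p\le\operatorname{tr}T_{\tau^{-2p}}\le\int\tau^{C-2p}<\infty.$$
If $a$ is unitary, then $|\db a^{-1}|=|\db a|$, and both $T_a^*T_a=1-\mathsf H_a^*\mathsf H_a$ and $T_aT_a^*=1-\mathsf H_{a^{-1}}^*\mathsf H_{a^{-1}}$ are invertible. The last statement follows because multiplication by a bounded map with compact support is compact on $\mathcal H(V)$.
\end{proof}

Let $E$ be of finite order. Let $V_j=\Lambda^j\C^N\otimes E$, with its metric multiplied by $(1+|w|^2)^j$, and put $H_j=\mathcal H(V_j)$. The interior product $\kappa_z:V_j\to V_{j-1}$ with $w-z$ has norm
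$$|\kappa_z|=|w-z|(1+|w|^2)^{-1/2}\le(1+|z|^2)^{1/2}.$$
Multiplication by $\kappa_z$ is therefore a temperate family $d(z):H_j\to H_{j-1}$, with $d^2=0$.

\begin{proposition}\label{koszul}
a) Give $E_z$ the norm $e^{-\phi(z)/2}|\cdot|$. The sequence
\begin{equation}\label{kos}
0\to H_N\xrightarrow{d(z)}\cdots\xrightarrow{d(z)}H_0\to E_z\to0,
\end{equation}
ending with evaluation at $z$, is exact. Its maps are temperate and have temperate lifts.

b) There are temperate families $h:H_j\to H_{j+1}$ with $dh+hd\equiv1$ and $h^2\equiv0$.

c) Every bundle of finite order is projective.
\end{proposition}

\begin{proof}
a) Evaluation is temperate by (\ref{mean}). It has temperate lifts by theorem \ref{L2}b, applied with the metric multiplied by $e^{-\phi}(1+|w-z|^2)^{N+1}$.

Extend in this way an orthonormal basis of $E_z$ and the dual basis of $E_z^*$. The matrix of their pairings is holomorphic, equal to $1$ at $z$, and bounded by $\tau(z)^C$ near $z$. So on a ball $B(z,\tau(z)^{-C})$ we get a holomorphic frame of $E$ which is bounded, together with its dual frame, by $\tau(z)^{C'}$.

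Let $f\in H_j$ be a cycle of (\ref{kos}) of norm $1$. In this frame regard $f$ as a vector of holomorphic $j$-forms. Cartan's homotopy formula gives $f=\kappa_zg_0$ on the ball, where
$$g_0(w)=\int_0^1t^j(\partial f)(z+t(w-z))\,dt.$$
On a smaller ball $|g_0|\le\tau(z)^C$. Let $\chi$ be a cutoff function for that ball. We now use the exterior algebra generated by $\C^N$ and the $d\bar w_i$, with the formalism of [An2003]. Put
$$\nabla=\kappa_z-\db,\qquad\theta=\sum_i\frac{\bar w_i-\bar z_i}{|w-z|^2}\,e_i,\qquad\vartheta=\sum_{q<N}\theta\wedge(\db\theta)^q.$$
Then $\nabla\vartheta=1$ for $w\ne z$. The form $f-\nabla(\chi g_0)$ is $\nabla$-closed and vanishes where $\chi=1$. Hence
$$g=\chi g_0+\vartheta\wedge(f-\nabla(\chi g_0))$$
satisfies $\nabla g=f$, and its weighted $L^2$ norm is at most $\tau(z)^C$. Its component $g_q$ of highest bidegree $(0,q)$ is $\db$-closed. If $q\ge1$, solve $\db v=g_q$ by theorem \ref{L2}a and replace $g$ by $g+\nabla v$. After at most $N$ such steps we have $g\in H_{j+1}$, $d(z)g=f$ and $\|g\|\le\tau(z)^C$.

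b) Let $k$ be the Moore--Penrose inverse of $d$ on $\bigoplus H_j$. It is smooth, and temperate with its first derivatives, by lemma \ref{kernel}. The operator $1-dk-kd$ is an orthogonal projection whose rank is that of $E$.

Let $\mathcal B$ and $\mathcal S$ be the bounded and the Hilbert--Schmidt operators on $\bigoplus H_j$, and put $\mathcal A^q=\mathcal T^q(\mathcal B)/\mathcal T^q(\mathcal S)$. By lemma \ref{dolb}, $(\mathcal A^\bullet,\db)$ is exact in positive degrees, and every closed element of $\mathcal A^0$ is the class of a temperate family.

Let $D$ be the graded commutator with $d$, acting on the coefficients of forms. It commutes with $\db$, and $D^2=0$. Since $Dk=1$ in $\mathcal A^0$, we have $x=D(kx)$ whenever $Dx=0$. Thus $k_0=k$ and $k_q=k\,\db k_{q-1}$ satisfy $Dk_q=\db k_{q-1}$. Starting with $u_N=0$, solve successively
$$\db u_{q-1}=k_q-Du_q,\qquad q=N,\dots,1.$$
At each step the right hand side is closed. Finally $k_0-Du_0$ is closed, so it is the class of a temperate family $h_0$. We keep only its part of degree $1$. Then $dh_0+h_0d\equiv1$. It follows that $dh_0d\equiv d$ and $dh_0^2\equiv h_0^2d$. So $h=h_0dh_0$ has both properties.

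c) Transposing (\ref{kos}) identifies $E^*$ with the kernel of $H_0^*\to H_1^*$, by an isomorphism of finite order. By b), lemma \ref{kernel}b applies to this kernel. It gives an injection $E^*\to\OO^q$ with upper and lower bounds of finite order. The same holds for $E$. Now use lemma \ref{split}.
\end{proof}

\begin{proof}[Proof of theorem \ref{stablethm}a]
Use (\ref{kos}) for the trivial bundle $E=\OO^m$. On $\bigoplus H_j$ the operator $T_P$ is selfadjoint, and $T_P-T_P^2=\mathsf H_P^*\mathsf H_P$ is in a Schatten class. Let $p$ be its spectral projection for $[\frac12,1]$. Then $p$ is independent of $z$, preserves degrees, and $p\equiv T_P$. Since $\kappa_z$ is holomorphic in $w$ and commutes with $P$, lemma \ref{hankel} gives $pd\equiv dp$.

So $d'=pdp$ and $h'=php$ satisfy $d'^2\equiv0$ and $d'h'+h'd'\equiv1$ on $\im p$. Hence $(d'+h')^2\equiv1+h'^2$, which is unipotent. The temperate family
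$$T=d'+h':\ pH_{\rm even}\to pH_{\rm odd}$$
is thus invertible modulo $\J$. Add a finite dimensional space to its source to make the index exceed $N$, and apply proposition \ref{generic} with $a=0$. The kernel of the resulting family represents the index class of $T$ in $[\Omega,\mathbb Z\times BU]$, up to a trivial bundle.

It remains to show that this class is that of $\im P$, up to a trivial bundle. This is a question about norm continuous Fredholm families, and we may work modulo compact operators. On $H_{\rm even}$ there are homotopies of Fredholm families
\begin{equation}\label{homot}
d+h\ \simeq\ d+k\ \simeq\ d+d^*=T_{\kappa_z+\kappa_z^*}\ \simeq\ T_{c_z},\qquad c_z=(\kappa_z+\kappa_z^*)/|\kappa_z|.
\end{equation}
All three are linear. The first goes through parametrices of $d$. In the second, $k$ and $d^*$ differ by a positive invertible function of $dd^*+d^*d$. In the third, $c_z$ is unitary for $w\ne z$, and the symbols are boundedly invertible outside a compact set, so lemma \ref{hankel} applies. These homotopies stay Fredholm after compression by $p$. For the first this was shown above. For the others, $p$ commutes with the operators modulo compact operators. So $T$ has the same index class as $pT_{c_z}p$.

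Fix a unitary map $\iota:V_{\rm even}\to V_{\rm odd}$, constant in the standard orthonormal frames and acting only on the factor $\Lambda\C^N$. The operator $T_\iota$ is invertible. Consider the unitary symbols
$$a_z(w)=c_zP(w)+\iota(1-P(w)),\qquad b_z(w)=c_zP(z)+\iota(1-P(z)).$$
Modulo compact operators, $T_{a_z}$ is the direct sum of $pT_{c_z}p$ and a constant Fredholm operator. By the last two homotopies of (\ref{homot}), which commute with constant matrices on $\C^m$, the family $T_{b_z}$ is homotopic to $(d+k)P(z)+T_\iota(1-P(z))$. This family is onto, and evaluation at $z$ identifies its kernel with $\im P(z)$. Finally
$$u_z=a_zb_z^{-1}=1+(c_z-\iota)\big(P(w)-P(z)\big)b_z^{-1}.$$
We have $|P(w)-P(z)|\le\tau(w)^C\min(1,|w-z|)$, and the derivatives of $c_z$ are $O(1+|w-z|^{-1})$. So $u_z$ is locally Lipschitz in $w$, even at $w=z$, with $|\db u_z|\le\tau(w)^C$. Here $C$ is independent of $z$ and $L$. By lemma \ref{hankel}, $T_{u_z}$ is a continuous family of invertible operators. Since $T_{a_z}-T_{u_z}T_{b_z}$ is compact, $T_{a_z}$ and $T_{b_z}$ have the same index class.
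\end{proof}

\begin{remark}
The kernel obtained here has temperate curvature, but in general it has no holomorphic complement with temperate bounds. This is why Hodge theory gives no obstruction.
\end{remark}

\begin{proof}[Proof of theorem \ref{stablethm}b]
Form (\ref{kos}) for $E_0^*$ and $E_1^*$ with the same weight. By lemma \ref{hankel}, the Toeplitz operators of the transpose of $u$ are invertible, and they intertwine the two differentials modulo $\J$. After this identification and transposition we have two exact sequences
\begin{equation}\label{cores}
0\to E_\nu\to H^0\xrightarrow{d_\nu}\cdots\xrightarrow{d_\nu}H^\ell\to0\qquad(\nu=0,1,\ \ell=N)
\end{equation}
on the same Hilbert spaces. They have temperate lifts, and $d_0\equiv d_1$. There is a common temperate family $h$ with $d_\nu h+hd_\nu\equiv1$ and $h^2\equiv0$.

We shorten both complexes until $\ell=1$. All these properties will be preserved, with one exception: for $\ell\ge2$ we allow in degree $\ell-1$ a cohomology bundle $W_\nu\sim0$, with the quotient norm. At the start $W_\nu=0$.

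Let $\ell\ge2$. Omit the index $\nu$, and write $H^{\ell-2}\xrightarrow aH^{\ell-1}\xrightarrow bH^\ell$ for the last two maps. Extend $h:H^\ell\to H^{\ell-1}$ by zero to $\tilde H=H^\ell\oplus\C^r$. The induced operator $\tilde H\to H^{\ell-1}/\im a$ has index $r-\operatorname{rank}W$. Take $r$ large, the same for both complexes. Proposition \ref{generic} gives $\tilde h\equiv h$ such that $(a,\tilde h)$ is temperately onto. The shortened complex is
$$\cdots\to H^{\ell-3}\xrightarrow{(d,0)}H^{\ell-2}\oplus\tilde H\xrightarrow{(a,\tilde h)}H^{\ell-1}\to0.$$
As new homotopy take $y\mapsto(hy,by)$ on $H^{\ell-1}$, take $(x,x')\mapsto hx$ on $H^{\ell-2}\oplus\tilde H$, and take $h$ in lower degrees. The two identities modulo $\J$ remain true, and the two shortened complexes are still congruent.

We compute the new cohomology. The family $b\tilde h:\tilde H\to H^\ell$ is temperately onto, because $b$ and $(a,\tilde h)$ are and $ba=0$. It is congruent to the constant projection. By proposition \ref{invar}, $V=\ker b\tilde h$ satisfies $V\sim0$.

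The map $\tilde h$ induces a surjection $V\to W$ with temperate norm and lifts. Indeed, if $y\in\ker b$ is written $ax+\tilde hx'$, then $x'\in V$. Its kernel is $W'=\tilde h^{-1}(\im a)$. By lemma \ref{split}, $V$ is isomorphic to $W\oplus W'$ with bounds of finite order, so $W'\sim0$. The second projection gives an exact sequence with temperate lifts
\begin{equation}\label{last}
0\to\ker a\to\ker(a,\tilde h)\to W'\to0.
\end{equation}
If $\ell\ge3$, then $\ker a=\im d$. So the new cohomology in degree $\ell-2$ is $W'$, and we continue. If $\ell=2$, then $\ker a=E$. The bundle $\ker(a,\tilde h)$ is projective by lemma \ref{kernel} and proposition \ref{koszul}c. So (\ref{last}) splits by lemma \ref{split}, and $\ker(a,\tilde h)\sim E$.

We end with families $T_0\equiv T_1$, temperately onto and invertible modulo $\J$, such that $\ker T_\nu\sim E_\nu$. If $N=1$ we have them from the start. Proposition \ref{invar} gives $E_0\sim E_1$.
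\end{proof}

\section{Extension to affine varieties and Stein manifolds}\label{ext}

Let $X$ be a closed submanifold of $\Omega$ of dimension $n$. Call it a \emph{temperate retract} if there is a holomorphic retraction $\varrho:\Omega\to X$ with $\tau\circ\varrho$ temperate. The case $X=\Omega$ is allowed. The derivatives of $\varrho$ are temperate, so pull-back by $\varrho$ and restriction to $X$ preserve all our growth conditions. For $z\in X$, the linear map $\varrho'(z)$ is uniformly bi-Lipschitz from $X\cap B(z,\tau(z)^{-C})$ into $T_zX$. So $X$ satisfies the covering hypothesis of lemma \ref{prob}b with its own dimension $n$, and $\mathrm{vol}(X\cap\Omega_R)\le R^C$.

\begin{theorem}\label{retract}
Let $X$ be a temperate retract of dimension $n\ge1$.

a) Let $P$ be a $C^1$ orthogonal projection matrix on $X$, of rank $r\ge n$, with temperate derivative. Then $\im P$ is topologically isomorphic to a bundle of finite order.

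b) Let $E_0,E_1$ be bundles of finite order and rank $r>n$ on $X$, with a unitary $C^1$ isomorphism $u$ such that $\db u$ is temperate. Then there is an isomorphism of finite order $E_0\to E_1$.
\end{theorem}

\begin{proof}
a) Apply theorem \ref{stablethm}a to $P\circ\varrho$, and then lemma \ref{kernel}. We get a holomorphic subbundle $E\subset X\times H$, stably isomorphic to $\im P$, which satisfies (\ref{thin}) and whose orthogonal projection has temperate derivative. We may suppose that its rank is at least $r$.

If the rank exceeds $n$, lemma \ref{prob} gives a constant linear form $\xi$ with $\|\xi|_{E_z}\|\ge\tau^{-C}$ on $X$. The subbundle $E\cap\ker\xi$ has the same properties as $E$, and its rank is one less. So we can reach rank $r$. Since $X$ has the homotopy type of a CW complex of dimension at most $n$, stably isomorphic complex bundles of rank $r\ge n$ are isomorphic.

b) By theorem \ref{stablethm}b and proposition \ref{koszul}c, applied to the pull-backs, $E_0$ and $E_1$ are projective and $E_0\sim E_1$. It suffices to cancel one trivial summand. So let $\Phi:E\oplus\OO\to E'\oplus\OO$ be an isomorphism of finite order, with $E$ projective of rank greater than $n$. Choose $t:E\to\OO^q$ and $t':\OO^q\to E$ of finite order with $t't=1$.

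Put $(x,a)=\Phi^{-1}(0,1)$, so that $|x|+|a|\ge\exp(-\tau^C)$. Let $y=t'\zeta$, with $\zeta$ uniformly distributed in the unit polydisc of $\C^q$. At points where $|a|\le\exp(-\tau^{C'})$, with $C'$ large, we have $|x+ay|\ge\frac12\exp(-\tau^C)$ for all $\zeta$. At the other points the linear map $a\,tt'$ has at least $n+1$ singular values greater than $\exp(-\tau^{C''})$. So lemma \ref{prob}b applies to $|t(x+ay)|$, with $\Lambda(\tau)$ of finite order. We obtain $y$ such that $|t(x+ay)|^{-1}$ is of finite order.

By lemma \ref{div}a on $\Omega$, there is a holomorphic linear form $\lambda$ on $E$, of finite order, with $\lambda(x+ay)=1$. Three transvections of finite order now transform $(x,a)$ into $(x+ay,a)$, then $(x+ay,1)$, then $(0,1)$. We may thus suppose that $\Phi(0,1)=(0,1)$. Then $\Phi$ induces an isomorphism of finite order between the quotients $E$ and $E'$.
\end{proof}

\begin{proof}[Proof of theorem \ref{nonlin}]
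By the Koszul--Malgrange theorem, $\db+\alpha$ is a holomorphic structure on the trivial Hermitian bundle. Its Chern connection is $d+\alpha-\alpha^*$, which has temperate curvature. Apply theorem \ref{retract}b with $X=\Omega$ and $u$ the identity from $\OO^r$ to this bundle.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
We use standard properties of globally subanalytic sets, called definable below [DM1996]. By the \L ojasiewicz inequality, a continuous definable function on a definable domain $\Omega$ is temperate, and it is H\"older continuous with temperate constants.

First, $X$ is a temperate retract of a definable Stein domain. In case (A), choose an algebraic subbundle of $X\times\C^N$ complementary to $TX$. For large $C$, the \L ojasiewicz inequality shows that $(x,v)\mapsto x+v$ is biholomorphic on the subset $\{|v|<(2+|x|^2)^{-C}\}$ of this bundle. This subset is Stein. Let $\Omega$ be its image and put $\varrho(x+v)=x$. In case (B), embed the ambient manifold in $\C^N$, choose a holomorphic complement, and use $\{x\in X,\ |v|<\eps\}$. In both cases the two functions $\tau$ on $X$ are bounded by powers of each other. By pull-back, it suffices to verify the hypotheses of theorem \ref{retract} on $\Omega$.

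By definable triviality of $\tau$ near infinity, there is a continuous definable homotopy $\Gamma_t:\Omega\to\Omega$ with $\Gamma_1=\mathrm{id}$ and $\Gamma_0(\Omega)\Subset\Omega$. Regularize it at the scale $\tau^{-C}$, join the regularized $\Gamma_1$ to the identity by segments, and reparametrize. We obtain a smooth homotopy with the same two properties, such that $\tau\circ\Gamma_t$ and the first derivatives of $\Gamma$ are temperate, uniformly in $t$.

a) A topological bundle is the image of a smooth orthogonal projection matrix $P_0$. The matrix $P=P_0\circ\Gamma_0$ defines an isomorphic bundle and has temperate derivative.

b) Choose a smooth unitary isomorphism $u_0:E_0\to E_1$. Define $u(z)$ by parallel transport of $u_0(\Gamma_0(z))$ along $t\mapsto\Gamma_t(z)$, for the Chern connections. The formula for the variation of parallel transport gives
$$|\nabla u|\le C\,|d\Gamma_0|\,|\nabla u_0|\circ\Gamma_0+C\int_0^1\big((|\Theta_{E_0}|+|\Theta_{E_1}|)\circ\Gamma_t\big)\,|\partial_t\Gamma_t|\,|d\Gamma_t|\,dt,$$
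which is temperate.

The statement on $K$-theory follows by adding trivial bundles.
\end{proof}

\begin{proof}[Proof of corollary \ref{cycles}]
Let $\eta\in H^{2p}(X,\mathbb Q)$; we may suppose $p\le n$. Since $X$ has finite homotopy type, there is a topological bundle whose Chern character is its rank plus $(-1)^{p-1}m\eta$, for some integer $m>0$. Its $p$-th Chern class is $(p-1)!\,m\eta$.

By the proofs of theorems \ref{main}a and \ref{retract}a, we may take this bundle to be $E^*$, where $E$ has rank $r\ge p$ and is the restriction of a kernel as in lemma \ref{kernel}b. With $t$ as in that lemma, $f(z)=tE_z$ is a holomorphic map from $X$ to the Grassmannian of $r$-planes in $\C^q$. Its derivative is temperate, and $E$ is the pull-back of the tautological bundle.

Let $\Sigma$ be the Schubert variety representing $c_p$ of the dual tautological bundle. For almost every $g\in U(q)$, $f$ is transverse to all strata of $g\Sigma$. Then $Z_g=f^{-1}(g\Sigma)$ has pure codimension $p$ and class $c_p(E^*)$. The average of the currents $[g\Sigma]$ is an invariant smooth form $\beta$. By Fubini's theorem,
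$$\int_{U(q)}\int_{Z_g}\tau^{-C}\omega^{n-p}\,dg=\int_X\tau^{-C}f^*\beta\wedge\omega^{n-p}.$$
The right hand side is finite for large $C$. So $\mathrm{vol}(Z_g\cap\{\tau<R\})=O(R^C)$ for almost every $g$.
\end{proof}

\section*{References}
{\small\parindent=0pt\parskip=3pt

[An2003] Andersson, M., \textit{Integral representation with weights I}, Math. Ann. \textbf{326} (2003).

[At1967] Atiyah, M.F., \textit{K-theory}, Benjamin, New York (1967).

[Ba1964] Bass, H., \textit{K-theory and stable algebra}, Publ. Math. IH\'ES \textbf{22} (1964).

[BdM1979] Boutet de Monvel, L., \textit{On the index of Toeplitz operators of several complex variables}, Invent. Math. \textbf{50} (1979).

[CD1978] Cowen, M.J. and Douglas, R.G., \textit{Complex geometry and operator theory}, Acta Math. \textbf{141} (1978).

[CG1975] Cornalba, M. and Griffiths, P., \textit{Analytic cycles and vector bundles on non-compact algebraic varieties}, Invent. Math. \textbf{28} (1975).

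[CT2008] Corti\~nas, G. and Thom, A., \textit{Comparison between algebraic and topological K-theory of locally convex algebras}, Adv. Math. \textbf{218} (2008).

[Dem2000] Demailly, J.P., \textit{On the Ohsawa--Takegoshi--Manivel $L^2$ extension theorem}, in Complex Analysis and Geometry, Progr. Math. \textbf{188}, Birkh\"auser (2000).

[Dem2012] Demailly, J.P., \textit{Complex Analytic and Differential Geometry}, open content book (2012).

[DM1996] van den Dries, L. and Miller, C., \textit{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996).

[EP1996] Eschmeier, J. and Putinar, M., \textit{Spectral Decompositions and Analytic Sheaves}, Oxford University Press (1996).

[Gra1958] Grauert, H., \textit{Analytische Faserungen \"uber holomorph-vollst\"andigen R\"aumen}, Math. Ann. \textbf{135} (1958).

[Gri1972] Griffiths, P., \textit{Function theory of finite order on algebraic varieties}, I(A) and I(B), J. Differential Geom. \textbf{6} and \textbf{7} (1972).

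[Le1964] Lelong, P., \textit{Fonctions enti\`eres ($n$ variables) et fonctions plurisousharmoniques d'ordre fini dans $\C^n$}, J. Analyse Math. \textbf{12} (1964).

[OT1987] Ohsawa, T. and Takegoshi, K., \textit{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987).

[RV2008] Rudelson, M. and Vershynin, R., \textit{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. \textbf{218} (2008).

[Scha2020] Schapira, P., \textit{Vanishing of temperate cohomology on complex manifolds}, arXiv:2003.11361.

[Sh1970] Shubin, M.A., \textit{On holomorphic families of subspaces of a Banach space}, Mat. Issled. \textbf{5} (1970).

[Sk1971] Skoda, H., \textit{$d''$-cohomologie \`a croissance lente dans $\C^n$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{4} (1971).

[Sk1978] Skoda, H., \textit{Morphismes surjectifs de fibr\'es vectoriels semi-positifs}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).

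[Sk2020] Skoda, H., \textit{A Dolbeault lemma for temperate currents}, arXiv:2003.11437.

[SY2021] Shi, Z. and Yao, L., \textit{A solution operator for the $\db$ equation in Sobolev spaces of negative index}, arXiv:2111.09245.

[Yao2024] Yao, L., \textit{A universal $\db$ solution operator on nonsmooth strongly pseudoconvex domains}, arXiv:2412.20312.

}
\end{document}
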